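\documentclass[reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{remas}[prop]{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\rT}{\rho^{T}}
\newcommand{\supp}{\operatorname{supp}}

\title[Van der Waals tails in a quantum Coulomb gas]{Van der Waals tails and the absence of exponential screening in a quantum Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a gas of positive and negative charges of equal mass, with Boltzmann or Bose statistics, whose Coulomb interaction is smoothed at short distances. We prove that in the thermodynamic limit the truncated density--density correlation does not decay exponentially. At every temperature and every admissible fugacity, its average over large shells is at least a positive multiple of $|x|^{-6}$. For this gas, this establishes the failure of exponential Debye screening conjectured by Brydges and Federbush, with the van der Waals exponent predicted by Alastuey and Martin. At weak coupling our lower bound on the amplitude tends to the value which perturbation theory predicts for Boltzmann statistics. The proof uses no cluster expansion. It rests on a correlation inequality obtained by completing a square, and on a bound for the fluctuations of the Coulomb force at high imaginary frequency.
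\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec_int}

Screening governs the behaviour of electrolytes, plasmas and metals. According to Debye and H\"uckel, each charge collects a cloud of opposite charge, and correlations fall off exponentially in spite of the long range of the Coulomb force. For dilute classical gases at high temperature this is a theorem of D.~Brydges \cite{B} and of D.~Brydges and P.~Federbush \cite{BF80}; see also \cite{I}.

Quantum mechanics is expected to destroy this picture. A quantum charge and its cloud form a fluctuating dipole. The surrounding charges cannot follow these fluctuations instantly, so two distant charges should attract each other by the same mechanism as two neutral atoms. Brydges and Federbush \cite{BF81} conjectured that exponential screening fails in the quantum case, and Brydges and E.~Seiler \cite{BS} supported this by a study of sources which depend on imaginary time. A.~Alastuey and Ph.~Martin \cite{AM} predicted that the equilibrium correlation of the particle density decays like $|x|^{-6}$. Their arguments are a semiclassical expansion, an analysis of the equilibrium hierarchy, and a model with two quantum charges in a classical plasma. F.~Cornu and Martin \cite{CM} and Cornu \cite{C96,C97} found algebraic tails term by term in diagrammatic expansions, and \cite{C97} gives the amplitudes at low density. These expansions are not known to converge.

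Brydges and G.~Keller \cite{BK} exhibited the power law in an approximation to the quantum plasma, and proposed a strategy for treating the plasma itself at low density. The subject is reviewed in \cite{BM}. To the best of our knowledge, the absence of exponential decay of the equilibrium density correlation has not been proved for any fully interacting quantum Coulomb gas in the continuum, at any temperature or density. In this paper we prove it for the charge symmetric gas whose thermodynamic limit was constructed by J.~Fr\"ohlich and Y.~M.~Park \cite{FP1,FP2}. The result holds at all temperatures and has the predicted exponent.

For finitely many atoms in their ground state the van der Waals--London law is well understood \cite{MS,LT,AS,ALR,BHHV}. Our argument bears some resemblance to the variational proof of J.-M.~Barbaroux, M.~Hartig, D.~Hundertmark and S.~Vugalter \cite{BHHV}. They project an arbitrary state, with respect to a positive semidefinite form, onto the correction suggested by perturbation theory. The orthogonal part enters with a good sign, and completing a square turns the first order dipole--dipole coupling into the sixth power law. The errors are controlled by a commutation formula and by the spectral gap of the atoms.

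A gas at positive temperature has neither a ground state nor a gap, but both steps have counterparts here. The positive form comes from two independent copies of the gas, as in Ginibre's inequalities \cite{G70,FP1}. The inequality which we extract from it is an analogue of one for Gaussian sums over lattices, due to O.~Regev and N.~Stephens-Davidowitz \cite{RS}, and is close in spirit to F.~Dunlop's inequalities for rotators \cite{D}. The gap is replaced by a large Matsubara frequency. That dipolar terms survive in current correlations is known from the analysis of sum rules \cite{MO,AM}. What we need, and prove, is a quantitative form of this which is uniform in the volume and in the distance.

We now define the model, in units with $\hbar=m=1$. Fix a real radial function $v_0\in C^\infty(\R^3)$ such that
\begin{equation}\label{eq_v}
\hat v_0\ge 0\qquad\text{and}\qquad v_0(x)=|x|^{-1}\quad\text{for } |x|\ge r_0 .
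\end{equation}
The interaction of two smooth, compactly supported, radial unit charges is an example. Let $\alpha>0$ be the square of the elementary charge and $v:=\alpha v_0$. For $N=N_++N_-$ particles, of which $N_\pm$ have sign $q_i=\pm1$, the Hamiltonian is
\begin{equation}\label{eq_H}
H_L:=\sum_{i=1}^N\Big(-\frac12\Delta_i+W_L(x_i)\Big)+\frac12\sum_{i,k=1}^N q_iq_k\,v(x_i-x_k),
\end{equation}
with the confining potential $W_L(x):=(|x|-L)_+^2$. The terms $i=k$ only shift the chemical potential. Some smoothing is necessary, since without the Pauli principle point charges are not thermodynamically stable.

The grand canonical state $\la\cdot\ra_L$ at inverse temperature $\beta>0$ and fugacity $z$ gives to the sector $(N_+,N_-)$ the weight
\begin{itemize}
\item $z^Ne^{-\beta H_L}/(N_+!N_-!)$ on $L^2(\R^{3N})$, with any $z>0$ (Boltzmann statistics);
\item $z^Ne^{-\beta H_L}$ on the functions which are symmetric within each species, with $0<z<1$ (Bose statistics).
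\end{itemize}
We call these values of $z$ admissible. Put $b_1=z$ and $b_j=0$ for $j\geq2$ in the first case, and $b_j=z^j/j$ in the second. The density of one species in the ideal gas is
\begin{equation}\label{eq_rho0}
\rho_0:=\sum_{j\ge1} j\,b_j\,(2\pi j\beta)^{-3/2}.
\end{equation}
The one- and two-particle densities, summed over both species, are defined by
\[
\Big\la\sum_i g(x_i)\Big\ra_L=\int g\,\rho_L,\qquad
\Big\la\sum_{i\ne k} g(x_i)g'(x_k)\Big\ra_L=\iint g(x)g'(y)\,\rho^{(2)}_L(x,y)\,dx\,dy .
\]
As $L\to\infty$ they converge weakly to a constant $\rho>0$ and to $\rho^2+\rT(x-y)$, where $\rT$ is bounded, radial and nonnegative. This goes back to \cite{FP1,FP2}, and we include a proof in Section~\ref{sec_ineq}.

\subsection{Arbitrary temperature and coupling}
For $\lambda>1$ we measure the tail of $\rT$ by
\begin{equation}\label{eq_A}
A_\lambda:=\liminf_{R\to\infty}\;
\frac{\int_{R<|x|<\lambda R}\rT(x)\,dx}{\int_{R<|x|<\lambda R}|x|^{-6}\,dx}\;\in[0,\infty].
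\end{equation}

\begin{theorem}[Absence of exponential screening]\label{thm_1}
Assume \eqref{eq_v}. For Boltzmann or Bose statistics, all $\alpha,\beta>0$, all admissible $z$ and all $\lambda>1$,
\[
A_\lambda>0 .
\]
In particular $\int|x|^3\rT(x)\,dx=\infty$, and $\rT(x)$ is not $o(|x|^{-6})$ as $|x|\to\infty$.
\end{theorem}

\begin{remas}\leavevmode
\begin{itemize}
\item No smallness is assumed. The theorem covers the dilute high temperature regime, where classical gases screen exponentially, as well as low temperatures.
\item The function $\rT$ is an equal time correlation of the ordinary particle density. It is twice the sum of the truncated correlations of like and of unlike charges, so at least one of these is not $o(|x|^{-6})$ either.
\item Hard walls in place of $W_L$ give the same $\rT$, see Proposition~\ref{prop_limit}.
\item The theorem is a lower bound for averages over shells of arbitrarily small relative width. We do not prove pointwise asymptotics or a matching upper bound. The proof uses charge symmetry and the positivity of the loop weights, so it does not apply to fermions or to unequal masses.
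\end{itemize}
\end{remas}

\noindent\textbf{Strategy of the proof of Theorem~\ref{thm_1}.} The Feynman--Kac formula turns the gas into a classical gas of charged loops. The correlation of two loops has a part $\Gamma$ which is even in their charges and a part $G$ which is odd. The function $\rT$ is an average of $\Gamma$, plus a nonnegative exchange term. Perturbation theory suggests that $G$ is a dipole--dipole interaction of order $|x|^{-3}$, which averages to zero, and that $\Gamma\approx G^2/2$, which is London's term. By completing a square we show that
\begin{equation}\label{eq_london}
\Gamma\ge \tfrac12\,G^2
\end{equation}
holds exactly, for every pair of loops.

It remains to show that $G$ is not screened. We test it against the dipole moments of the two loops at a Matsubara frequency $\nu$. Two integrations by parts give the bare dipolar kernel and a remainder, which is the covariance of the total electric fields felt by the particles in two distant regions of size $R$. The main term is of order $R^3$, and we prove that the remainder is at most $C\nu^{-2}R^3+o(R^3)$. One large frequency, independent of $R$, then suffices.

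\subsection{The amplitude at weak coupling}
Summing over all frequencies and directions gives an explicit constant.

\begin{theorem}[Van der Waals amplitude]\label{thm_2}
Fix $v_0$, $\beta$, an admissible $z$ and $\lambda>1$. Then $\rho\to2\rho_0$ as $\alpha\to0$, and
\[
\liminf_{\alpha\to0}\frac{A_\lambda}{\rho^2\beta^4\alpha^2}\ge\frac1{240}.
\]
\end{theorem}

\begin{remas}\leavevmode
\begin{itemize}
\item The limit $R\to\infty$ is taken first. The statement therefore concerns distances far beyond the Debye length.
\item With units restored the constant is $\rho^2\beta^4\hbar^4\alpha^2/(240\,m^2)$, which vanishes in the classical limit. It is the leading amplitude predicted in \cite{C97}, specialized to a symmetric plasma. For Boltzmann statistics the bound should thus be optimal. For Bose statistics we have discarded positive terms.
\end{itemize}
\end{remas}

Section~\ref{sec_loop} recalls the loop gas and its Gaussian representation. In Section~\ref{sec_ineq} we prove \eqref{eq_london} and take the thermodynamic limit. Section~\ref{sec_rem} contains the remainder estimate, and Section~\ref{sec_dip} identifies the dipolar part of $G$. Theorems~\ref{thm_1} and \ref{thm_2} are proved in Section~\ref{sec_proof}. Two moment bounds are deferred to Appendix~\ref{sec_app}.

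\section{Loop representation}\label{sec_loop}

\subsection{Loops}
Let $B$ be a Brownian bridge in $\R^3$ of duration $j\beta$. Let $\mathbb P_j$ be the law of $\zeta=B-(j\beta)^{-1}\int_0^{j\beta}B\,dt$, extended periodically. Each component of $\zeta$ is a centered Gaussian process, with covariance $(-\partial_t^2)^{-1}$ on the $j\beta$-periodic functions of mean zero. A \emph{loop} is a path $\omega=x+\zeta$ together with its winding number $j=j(\omega)$. We call $\bar\omega:=x$ its center and $\zeta$ its shape. Define
\[
\ell^0:=\sum_{j\ge1}b_j(2\pi j\beta)^{-3/2}\,\mathbb P_j,\qquad d\ell:=dx\,d\ell^0(\zeta),\qquad
d\ell_L:=e^{-\int_0^{j\beta}W_L(\omega(t))dt}\,d\ell .
\]
The measures $\ell^0$ and $\ell_L$ are finite, and $j$ has moments of all orders under both. So does $\sup|\zeta|$ under $\ell^0$.

At time $\tau\in[0,\beta]$ a loop carries $j$ particles, located at $\omega(\tau+s\beta)$ with $s=0,\dots,j-1$. Sums over $s$ always have this range. For a function $g$ on $\R^3$ we write $g^\sharp(\omega):=\sum_s g(\omega(s\beta))$. Integrating first over the center, we get for $p\ge0$ and every $\tau$
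\begin{equation}\label{eq_free}
\int j^p\sum_s g(\omega(\tau+s\beta))\,d\ell=C_p\int g,\qquad
\int j^p\,(g^\sharp)^2\,d\ell\le C_{p+1}\|g\|_2^2,
\end{equation}
where $C_p<\infty$ and $C_0=\rho_0$.

By \eqref{eq_v}, $w:=-\Delta v$ belongs to $C_0^\infty(\R^3)$, and $\hat v(k)=\hat w(k)/|k|^2\ge0$. Hence $v=\kappa*\kappa$ with a real radial function $\kappa$ that lies in all Sobolev spaces $H^n(\R^3)$. Put $\kappa_x:=\kappa(\cdot-x)$ and $\partial_a\kappa_x:=\partial\kappa_x/\partial x_a$. In $L^2(\R^3)$,
\begin{equation}\label{eq_kappa}
\begin{gathered}
(\kappa_x,\kappa_y)=v(x-y),\qquad (\partial_a\kappa_x,\kappa_y)=\partial_av(x-y),\\
(\partial_a\kappa_x,\partial_b\kappa_y)=-\partial_a\partial_bv(x-y).
\end{gathered}
\end{equation}
We also write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of the real Hilbert space $\cK:=L^2([0,\beta];L^2(\R^3))$. Each loop defines a vector $f_\omega\in\cK$ by
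\[
f_\omega(\tau):=\sum_s\kappa_{\omega(\tau+s\beta)},\qquad \|f_\omega\|^2\le j^2\beta v(0).
\]
For a finite collection of loops $\omega_n$ with signs $q_n=\pm1$ we set
\[
\Theta:=\sum_nq_nf_{\omega_n},\qquad U:=\tfrac12\|\Theta\|^2 .
\]
By the Feynman--Kac formula and the cycle decomposition of permutations \cite{G71}, the partition function is
\begin{equation}\label{eq_Xi}
\Xi_L=\sum_{p\ge0}\frac1{p!}\sum_{q_1,\dots,q_p=\pm1}\int e^{-U}\,d\ell_L(\omega_1)\cdots d\ell_L(\omega_p).
\end{equation}
We use $\la\cdot\ra_L$ also for the probability measure on collections of signed loops defined by \eqref{eq_Xi}. Indices $n$ refer to loops and indices $i,k$ to particles.

We need the following part of the correspondence. Let $F$ be a real function of the particle configuration, symmetric within each species and bounded by a polynomial in $N$. Let $F(\tau)$ be its value on the particles carried by the loops at time $\tau$. Then $\la F(\tau)\ra_L$ is the quantum expectation of $F$, and with $t=|\tau-\tau'|$
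\begin{equation}\label{eq_FK}
\la F(\tau)F(\tau')\ra_L=\Xi_L^{-1}\operatorname{Tr}\big(e^{-(\beta-t)H_L}F\,e^{-tH_L}F\big).
\end{equation}
Here the trace includes the sum over the sectors with their statistical weights.

\subsection{The Gaussian field}
Let $\phi(f)$, $f\in\cK$, be the centered Gaussian process with covariance $(f,g)$, in a jointly measurable version, and let $\E$ be its expectation. For a finite measure $\mu$ on loops define
\[
\Xi_\mu:=\E\,e^{2\int\cos\phi(f_\omega)d\mu},\qquad
\E_\mu[\,\cdot\,]:=\Xi_\mu^{-1}\,\E\big[\,\cdot\;e^{2\int\cos\phi(f_\omega)d\mu}\big],
\]
and $Z_\mu(f):=\E_\mu[\cos\phi(f)]$. Note that $\E_\mu$ is a probability measure which is even in $\phi$. We use the index $L$ when $\mu=\ell_L$. This agrees with \eqref{eq_Xi}, because $e^{-U}=\E\prod_ne^{\ii q_n\phi(f_{\omega_n})}$.

The same identity, summed over all loops but $p$ of them, gives
\begin{equation}\label{eq_mecke}
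\begin{split}
&\Big\la\sum_{n_1,\dots,n_p\ \mathrm{distinct}}F\big(q_{n_1},\omega_{n_1},\dots,q_{n_p},\omega_{n_p}\big)\Big\ra_L\\
&\qquad=\sum_{q_1,\dots,q_p}\int F(q_1,\omega_1,\dots,q_p,\omega_p)\;\E_L\Big[\prod_{r=1}^pe^{\ii q_r\phi(f_{\omega_r})}\Big]\,d\ell_L^{\otimes p}.
\end{split}
\end{equation}
Thus a sum over a loop becomes an integral against $2\cos\phi(f_\omega)\,d\ell_L$. If the summand contains the factor $q_n$, it becomes an integral against $2\ii\sin\phi(f_\omega)\,d\ell_L$.

\section{The correlation inequality and the thermodynamic limit}\label{sec_ineq}

For $f,g\in\cK$ we define
\begin{equation}\label{eq_GG}
\begin{split}
\Gamma_\mu(f,g)&:=\tfrac12\big(Z_\mu(f+g)+Z_\mu(f-g)\big)-Z_\mu(f)Z_\mu(g),\\
G_\mu(f,g)&:=\tfrac12\big(Z_\mu(f-g)-Z_\mu(f+g)\big).
\end{split}
\end{equation}
These are the covariances under $\E_\mu$ of $\cos\phi(f),\cos\phi(g)$ and of $\sin\phi(f),\sin\phi(g)$. Both are at most $1$ in absolute value.

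\begin{lem}[Completing the square]\label{lem_square}
For every finite $\mu$ and all $f,g\in\cK$ we have $\Gamma_\mu(f,g)\ge\frac12G_\mu(f,g)^2$.
\end{lem}

\begin{proof}
We omit the index $\mu$. Let $\phi'$ be an independent copy of $\phi$. The fields $\phi_\pm=\frac12(\phi\pm\phi')$ are independent, identically distributed and symmetric. The product of the weights of $\phi$ and $\phi'$ is
\[
K(\phi_+,\phi_-):=\exp\Big(4\int\cos\phi_+(f_\omega)\cos\phi_-(f_\omega)\,d\mu\Big).
\]
For bounded real functions $A,B$ of one field set
\[
\la A,B\ra_K:=\Xi^{-2}\,\E\big[A(\phi_+)B(\phi_-)K(\phi_+,\phi_-)\big].
\]
This symmetric form is positive semidefinite, since expanding the exponential gives
\[
\la A,A\ra_K=\Xi^{-2}\sum_{p\ge0}\frac{4^p}{p!}\int\Big(\E\Big[A(\phi_+)\prod_{r=1}^p\cos\phi_+(f_{\omega_r})\Big]\Big)^2d\mu^{\otimes p}.
\]
Let $c_f$ be the function $\phi\mapsto\cos\phi(f)$. We have $\phi(f)+\phi'(g)=\phi_+(f+g)+\phi_-(f-g)$, and $K$ is even in each argument. Therefore
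\[
Z(f)Z(g)=\Xi^{-2}\,\E\big[e^{\ii\phi(f)+\ii\phi'(g)}K\big]=\la c_{f+g},c_{f-g}\ra_K .
\]
The case $g=0$ reads $\|c_f\|_K^2=Z(f)\le1$.

Put $d:=c_{f-g}-c_{f+g}$ and take $y:=c_{f-g}+c_{f+g}$ as a trial vector. Then $\|d\|_K^2=2\Gamma$, $\la d,y\ra_K=2G$ and $\|y\|_K^2\le4$. Hence
\[
0\le\big\|d-\tfrac12Gy\big\|_K^2\le2\Gamma-2G^2+G^2 .\qedhere
\]
\end{proof}

For finite measures $\mu,\mu'$, differentiation and Lemma~\ref{lem_square} give
\begin{equation}\label{eq_mono}
\frac{d}{dt}Z_{\mu+t\mu'}(f)=2\int\Gamma_{\mu+t\mu'}(f,f_\omega)\,d\mu'(\omega)\in\Big[0,\,2\int d\mu'\Big].
\end{equation}
So $Z_\mu(f)$ is increasing in $\mu$ and continuous in total variation. Comparison with $\mu=0$ yields the first of the bounds
\begin{equation}\label{eq_gauss}
e^{-\|f\|^2/2}\le Z_\mu(f)\le1,\qquad \E_\mu[\phi(f)^2]\le\|f\|^2 .
\end{equation}
The second follows from the first on replacing $f$ by $tf$ and letting $t\to0$.

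\begin{prop}[Thermodynamic limit, cf.\ \cite{FP1,FP2}]\label{prop_limit}
Let $Z(f)$ be the supremum of $Z_\mu(f)$ over all finite measures $\mu\le\ell$. If $0\le g_L\le1$, if $g_L\ell$ is finite and if $g_L\to1$ pointwise, then $Z_{g_L\ell}(f)\to Z(f)$. The function $Z$ is invariant under Euclidean motions.

Define $\Gamma$ and $G$ by \eqref{eq_GG} with $Z$ in place of $Z_\mu$. The limits $\rho$ and $\rT$ exist and have the properties stated in the introduction. Moreover,
\begin{equation}\label{eq_rho}
\rho=2\int j\,Z(f_\zeta)\,d\ell^0(\zeta),
\end{equation}
and for every measurable $g\ge0$
\begin{equation}\label{eq_rhoT}
\int g\,\rT\ge4\int dx\iint g\big(x+\zeta(0)-\zeta'(0)\big)\,\Gamma(f_{x+\zeta},f_{\zeta'})\,d\ell^0(\zeta)\,d\ell^0(\zeta').
\end{equation}
\end{prop}

\begin{proof}
If $\mu=g\ell$ is finite with $0\le g\le1$, then $\min(g_L,g)\ell\to\mu$ in total variation. By \eqref{eq_mono}, $\liminf_LZ_{g_L\ell}(f)\ge Z_\mu(f)$, which proves the convergence. Euclidean motions preserve $\ell$ and act orthogonally on $\cK$, so they preserve the supremum.

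Let $g,g'$ be bounded with compact support. Formula \eqref{eq_mecke} gives $\int g\rho_L=2\int g^\sharp Z_L(f_\omega)\,d\ell_L$ and
\begin{align*}
&\iint g(x)g'(y)\big(\rho_L^{(2)}(x,y)-\rho_L(x)\rho_L(y)\big)\,dx\,dy\\
&\qquad=4\iint g^\sharp(\omega)\,g'^\sharp(\omega')\,\Gamma_L(f_\omega,f_{\omega'})\,d\ell_L\,d\ell_L\\
&\qquad\qquad+2\int\sum_{s\ne s'}g(\omega(s\beta))\,g'(\omega(s'\beta))\,Z_L(f_\omega)\,d\ell_L .
\end{align*}
We let $L\to\infty$ by dominated convergence. This gives \eqref{eq_rho}, and $\rho>0$ follows from \eqref{eq_gauss}.

The two terms on the right converge to nonnegative, Euclidean invariant measures on $\R^6$. Both have bounded densities. For the first this follows from \eqref{eq_free} and $\Gamma\le1$. For the second it follows because the joint density of $\omega(s\beta)$ and $\omega(s'\beta)$ is $b_j$ times a product of two heat kernels at times $\ge\beta$. Keeping only the first term, and in it only $s=s'=0$, we obtain \eqref{eq_rhoT}.
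\end{proof}

Next we introduce the dipole moments of a loop. Let $\cM$ be the set of functions $\sqrt{2/\beta}\cos\nu t$ and $\sqrt{2/\beta}\sin\nu t$ with $\nu\in\frac{2\pi}\beta\{1,2,\dots\}$. Whenever $h\in\cM$ is given, $\nu$ denotes its frequency. Note that
\begin{equation}\label{eq_zeta4}
\int_0^\beta h^2=1,\qquad \sum_{h\in\cM}\nu^{-4}=\frac{\beta^4}{720}.
\end{equation}
For $h\in\cM$ and $a\in\{1,2,3\}$ let
\[
\xi_{ha}(\omega):=\nu\int_0^{j\beta}h(t)\,\omega_a(t)\,dt .
\]
These functions depend only on the shape. Under $\mathbb P_j$ they are independent centered Gaussians of variance $j$. In $L^2(\ell^0)$ they are therefore orthogonal, with squared norm $\rho_0$. We set
\begin{align*}
\bar\Gamma(x)&:=4\iint\Gamma(f_{x+\zeta},f_{\zeta'})\,d\ell^0\,d\ell^0,\\
\bar G_{hab}(x)&:=4\iint\xi_{ha}(\zeta)\,\xi_{hb}(\zeta')\,G(f_{x+\zeta},f_{\zeta'})\,d\ell^0\,d\ell^0 .
\end{align*}
From now on $\lambda>1$ is fixed and $S:=\{x\in\R^3:1<|x|<\lambda\}$.

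\begin{lem}\label{lem_reduce}
For every $x$,
\begin{equation}\label{eq_bessel}
\sum_{h,a,b}\bar G_{hab}(x)^2\le8\rho_0^2\,\bar\Gamma(x).
\end{equation}
For every compact $S'\subset S$, as $R\to\infty$,
\begin{equation}\label{eq_center}
\int_{RS'}\bar\Gamma\le\int_{RS}\rT+o(R^{-3}).
\end{equation}
\end{lem}

\begin{proof}
Lemma~\ref{lem_square} passes to the limit. Together with Bessel's inequality in $L^2(\ell^0\otimes\ell^0)$ it gives
\[
\sum_{h,a,b}\bar G_{hab}^2\le16\rho_0^2\iint G^2\,d\ell^0d\ell^0\le32\rho_0^2\iint\Gamma\,d\ell^0d\ell^0=8\rho_0^2\,\bar\Gamma .
\]
For \eqref{eq_center} take $g=1_{RS}$ in \eqref{eq_rhoT}, and let $\delta>0$ be the distance from $S'$ to the complement of $S$. If $x\in RS'$, then $g(x+\zeta(0)-\zeta'(0))=1$ unless $|\zeta(0)-\zeta'(0)|\ge\delta R$. The latter set has $\ell^0\otimes\ell^0$-measure $O(R^{-p})$ for every $p$. Since $0\le\Gamma\le1$, the claim follows.
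\end{proof}

\section{Remainder estimate}\label{sec_rem}

Fix $h\in\cM$, a direction $a$ and a real function $u\in C_0^\infty(\R^3)$. Let $\partial$ be the derivative with respect to $\varepsilon$, at $\varepsilon=0$, under the deformation $\omega_a(t)\to\omega_a(t)+\varepsilon h(t)$ of a loop. This deformation does not move the center. We have
\begin{equation}\label{eq_cA}
\partial f_\omega(\tau)=h(\tau)\sum_s\partial_a\kappa_{\omega(\tau+s\beta)},\qquad\text{and we put}\qquad
\cA:=\sum_nu(\bar\omega_n)\,\partial f_{\omega_n}.
\end{equation}
Up to a sign, $(\cA,\Theta)$ is a Fourier coefficient in imaginary time of the total electric field felt by the loops centered in $\supp u$. In this section and in Appendix~\ref{sec_app}, the constants $C$ and $M$ depend only on $v_0$, $\beta$ and $z$.

\begin{prop}[Remainder estimate]\label{prop_rem}
There is $M<\infty$ such that for all $L,\alpha,h,a$ and $u$
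\[
\big\la(\cA,\Theta)^2\big\ra_L\le M\alpha^2\nu^{-2}\|u\|_2^2+M(\alpha+\alpha^2)\|\nabla u\|_2^2 .
\]
\end{prop}

For the proof we evaluate $u$ at the particles instead of the centers. Write $\cA=\tilde\cA+\cB$, where
\[
\tilde\cA(\tau):=h(\tau)\sum_iu(x_i(\tau))\,\partial_a\kappa_{x_i(\tau)},\qquad \cB:=\sum_n\gamma_{\omega_n},
\]
and
\[
\gamma_\omega(\tau):=h(\tau)\sum_sc_s(\omega,\tau)\,\partial_a\kappa_{\omega(\tau+s\beta)},\qquad
c_s(\omega,\tau):=u(\bar\omega)-u(\omega(\tau+s\beta)).
\]
Since $\nu\ge2\pi/\beta$, Proposition~\ref{prop_rem} follows from the next two lemmas.

\begin{lem}\label{lem_high}
We have $\la(\tilde\cA,\Theta)^2\ra_L\le C\alpha^2\nu^{-2}\big(\|u\|_2^2+\|\nabla u\|_2^2\big)$.
\end{lem}

\begin{proof}
By \eqref{eq_kappa}, $(\tilde\cA,\Theta)=\int_0^\beta h(\tau)F(\tau)\,d\tau$ with
\[
F:=\sum_{i,k}u(x_i)\,q_k\,\partial_av(x_i-x_k).
\]
In each sector $F$ is bounded and has bounded derivatives. We use the standard bound of a susceptibility by a double commutator, cf.\ \cite{DLS}.

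Let $\psi_m$ be an orthonormal basis of eigenfunctions of $H_L$ in all sectors, with eigenvalues $E_m$ and Gibbs probabilities $p_m$. The right side of \eqref{eq_FK} is invariant under $t\to\beta-t$. It is thus an even $\beta$-periodic convolution kernel, and $h$ is one of its eigenfunctions. With $F_{mm'}=\la\psi_m,F\psi_{m'}\ra$ we obtain
\begin{align*}
\la(\tilde\cA,\Theta)^2\ra_L&=\int_0^\beta\cos(\nu t)\,\la F(t)F(0)\ra_L\,dt\\
&=\sum_{m,m'}|F_{mm'}|^2\,\frac{(p_m-p_{m'})(E_{m'}-E_m)}{(E_{m'}-E_m)^2+\nu^2}.
\end{align*}
Only pairs from the same sector contribute, and all terms are nonnegative. Hence the sum is at most
\[
\frac2{\nu^2}\sum_mp_m\big\la F\psi_m,(H_L-E_m)F\psi_m\big\ra=\frac1{\nu^2}\Big\la\sum_i|\nabla_iF|^2\Big\ra_L .
\]
The last step is the commutation formula $\la F\psi,(H_L-E)F\psi\ra=\frac12\la\psi,|\nabla F|^2\psi\ra$ for an eigenfunction $\psi$. This formula also shows that the sums over $m,m'$ converge absolutely in each sector, which justifies the rearrangement.

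The derivative of $F$ with respect to the $b$-th coordinate of $x_i$ is
\begin{multline*}
\partial_bu(x_i)\sum_kq_k\,\partial_av(x_i-x_k)+u(x_i)\sum_kq_k\,\partial_a\partial_bv(x_i-x_k)\\
-q_i\sum_ku(x_k)\,\partial_a\partial_bv(x_i-x_k).
\end{multline*}
The functions $\partial_av$ and $\partial_a\partial_bv$ lie in $L^2\cap L^\infty$. Convolution with $\partial_a\partial_bv$ is bounded on $L^2$, because its multiplier is $-k_ak_b\hat w(k)/|k|^2$. All these norms are proportional to $\alpha$. We apply Lemma~\ref{lem_odd} to the first two terms and Lemma~\ref{lem_even} to the third, and the claim follows.
\end{proof}

\begin{lem}\label{lem_cut}
We have $\la(\cB,\Theta)^2\ra_L\le C\alpha\|\nabla u\|_2^2$.
\end{lem}

\begin{proof}
Replace $\Theta$ by $\Theta+t\cB$ in \eqref{eq_Xi}. The Gaussian representation of the resulting sum is
\[
\Xi_L(t)=\E\exp\Big(2\int\cos\phi(f_\omega)\,e^{\ii t\phi(\gamma_\omega)}\,d\ell_L\Big).
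\]
Since $\|f_\omega\|$ and $\|\gamma_\omega\|$ are bounded by a multiple of $j$, both expressions may be differentiated twice at $t=0$. This gives
\begin{multline*}
\big\la(\cB,\Theta)^2-\|\cB\|^2\big\ra_L=-\E_L\Big[\Big(2\int\cos\phi(f_\omega)\,\phi(\gamma_\omega)\,d\ell_L\Big)^2\Big]\\
-2\int\E_L\big[\cos\phi(f_\omega)\,\phi(\gamma_\omega)^2\big]\,d\ell_L .
\end{multline*}
We drop the first term on the right and use \eqref{eq_gauss} in the second:
\begin{equation}\label{eq_B}
\la(\cB,\Theta)^2\ra_L\le\la\|\cB\|^2\ra_L+2\int\|\gamma_\omega\|^2\,d\ell .
\end{equation}

By \eqref{eq_kappa}, for any real numbers $c_i$ and points $x_i$,
\begin{equation}\label{eq_dip}
\begin{split}
\Big\|\sum_ic_i\,\partial_a\kappa_{x_i}\Big\|_2^2&\le\sum_{b=1}^3\Big\|\sum_ic_i\,\partial_b\kappa_{x_i}\Big\|_2^2=\sum_{i,k}c_ic_k\,w(x_i-x_k)\\
&\le\sum_ic_i^2\sum_k|w(x_i-x_k)| .
\end{split}
\end{equation}
We apply this at each time $\tau$ to both terms in \eqref{eq_B}. The particles $k$ on the same loop as $i$ contribute at most $j\|w\|_\infty$ to the inner sum. By \eqref{eq_mecke}, $Z_L\le1$ and \eqref{eq_free}, the particles on other loops contribute at most $2\rho_0\|w\|_1$. So the right side of \eqref{eq_B} is at most
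\[
C\alpha\int_0^\beta h(\tau)^2\int j\sum_sc_s(\omega,\tau)^2\,d\ell\,d\tau .
\]
Finally, $\int|u(x)-u(x+\zeta(t))|^2dx\le|\zeta(t)|^2\|\nabla u\|_2^2$, and $j^2\sup|\zeta|^2$ is integrable with respect to $\ell^0$.
\end{proof}

\section{The dipole--dipole correlation}\label{sec_dip}

We call a pair of real functions $\chi,\chi'\in C_0^\infty(\R^3)$ a \emph{test pair} if $S':=\supp\chi-\supp\chi'$ is contained in $S$. To a test pair we associate
\[
\psi(x):=\int\chi(x+y)\chi'(y)\,dy,\qquad\text{so that}\qquad\iint\chi(x)\chi'(y)K(x-y)\,dx\,dy=\int K\psi
\]
for locally integrable $K$ on $S$. These functions $\psi$ are dense in $L^2(S)$, as one sees by taking $\chi\in C_0^\infty(S)$ and an approximate identity $\chi'$. Let
\[
T_{ab}(x):=\partial_a\partial_b|x|^{-1},\qquad\sum_{a,b}T_{ab}(x)^2=6|x|^{-6}.
\]

\begin{prop}[The dipolar term is not screened]\label{prop_dip}
Fix $h,a,b$ and a test pair. Then, as $R\to\infty$,
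\begin{multline*}
\Big|\int\big(\nu^2R^3\bar G_{hab}(Rx)+\alpha\rho^2\,T_{ab}(x)\big)\psi(x)\,dx\Big|\\
\le M\alpha^2\nu^{-2}\|\chi\|_2\|\chi'\|_2+O\Big(\Big(R^{-3}\int_{RS'}\bar\Gamma\Big)^{1/2}\Big)+o(1),
\end{multline*}
where $M$ is the constant of Proposition~\ref{prop_rem}.
\end{prop}

\begin{proof}
Put $u:=\chi(\cdot/R)$ and $u':=\chi'(\cdot/R)$. The supports of these functions are more than $R$ apart. Let $\partial$ and $\cA$ be as in Section~\ref{sec_rem}. A prime on these or on the objects below means that $(u,a)$ is replaced by $(u',b)$.

\emph{Step 1: integration by parts.} Gaussian integration by parts in the coordinate $\xi_{ha}$, at fixed center, gives
\[
\int u(\bar\omega)\,\partial F\,d\ell_L=\nu\int u(\bar\omega)\,\xi^LF\,d\ell_L,\qquad
\xi^L:=\xi_{ha}+\frac1\nu\int_0^{j\beta}h\,\partial_aW_L(\omega)\,dt .
\]
Let $\partial_n$ be $\partial$ acting on the $n$-th loop, and define
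\[
X:=\sum_nq_nu(\bar\omega_n)\,\xi^L(\omega_n),\qquad D:=\sum_nq_nu(\bar\omega_n)\,\partial_n .
\]
Since $q_n^2=1$, we have $D\Theta=\cA$ and $DU=(\cA,\Theta)$. Integrating by parts in each loop of \eqref{eq_Xi}, we get
\begin{equation}\label{eq_ibp}
\nu\la XF\ra_L=\la DF\ra_L-\la F\,(\cA,\Theta)\ra_L .
\end{equation}
We use this only for functions $F$ which are bounded, together with $DF$, by polynomials in $N$ and in the quantities $\sup|\omega_n|$ of the loops centered in $\supp u\cup\supp u'$. All terms are then integrable.

The derivatives leave the centers fixed, and $uu'=0$. Hence $DX'=0$ and $D'\cA=0$. Apply \eqref{eq_ibp} with $F=X'$, and then its primed version with $F=(\cA,\Theta)$. The result is the exact identity
\begin{equation}\label{eq_exact}
\nu^2\la XX'\ra_L=-\la(\cA,\cA')\ra_L+\la(\cA,\Theta)(\cA',\Theta)\ra_L .
\end{equation}

\emph{Step 2: the left side.} Only distinct loops contribute to $XX'$. By \eqref{eq_mecke},
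\[
\la XX'\ra_L=-4\iint u(\bar\omega)u'(\bar\omega')\,\xi^L(\omega)\,\xi'^L(\omega')\,G_L(f_\omega,f_{\omega'})\,d\ell_L\,d\ell_L .
\]
For each loop, $\xi^L=\xi_{ha}$ once $L$ is large. Moreover $|\xi^L-\xi_{ha}|$ is bounded by a multiple of $j\sup|\omega|$, uniformly in $L$. By dominated convergence and translation invariance,
\begin{equation}\label{eq_left}
\lim_{L\to\infty}\la XX'\ra_L=-\iint u(x)u'(y)\,\bar G_{hab}(x-y)\,dx\,dy=-R^3\int R^3\bar G_{hab}(Rx)\,\psi(x)\,dx .
\end{equation}

\emph{Step 3: the main term.} By \eqref{eq_kappa} and \eqref{eq_mecke}, $-\la(\cA,\cA')\ra_L$ converges as $L\to\infty$ to
\begin{equation}\label{eq_main}
4\iint u(\bar\omega)u'(\bar\omega')\,\big(Z(f_\omega)Z(f_{\omega'})+\Gamma(f_\omega,f_{\omega'})\big)\,I(\omega,\omega')\,d\ell\,d\ell,
\end{equation}
where
\[
I(\omega,\omega'):=\int_0^\beta h(\tau)^2\sum_{s,s'}\partial_a\partial_bv\big(\omega(\tau+s\beta)-\omega'(\tau+s'\beta)\big)\,d\tau .
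\]
Let $R\ge2r_0$ and $\sigma:=\sup|\zeta|+\sup|\zeta'|$. For $|\bar\omega-\bar\omega'|\ge R$ we have
\[
I(\omega,\omega')=jj'\Big(\alpha\,T_{ab}(\bar\omega-\bar\omega')+O\big(R^{-4}(1+\sigma)^4\big)\Big).
\]
For $\sigma\le R/2$ this is the mean value theorem, and otherwise it holds because $\partial_a\partial_bv$ is bounded. The error contributes $O(R^2)$ to \eqref{eq_main}.

The function $Z(f_\omega)$ does not depend on the center. By \eqref{eq_rho}, the part of the leading term which contains $Z(f_\omega)Z(f_{\omega'})$ is therefore exactly $\alpha\rho^2R^3\int T_{ab}\psi$. In the part which contains $\Gamma$ we use $|T_{ab}|\le2R^{-3}$, the Cauchy--Schwarz inequality and $\Gamma^2\le\Gamma$. This bounds it by a constant times
\[
R^{-3}\Big(\iint|uu'|\,(jj')^2\,d\ell\,d\ell\Big)^{1/2}\Big(\iint|uu'|\,\Gamma\,d\ell\,d\ell\Big)^{1/2}=O\Big(\Big(R^3\int_{RS'}\bar\Gamma\Big)^{1/2}\Big).
\]

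\emph{Step 4: the remainder.} We have $\|u\|_2^2=R^3\|\chi\|_2^2$ and $\|\nabla u\|_2^2=O(R)$, and likewise for $u'$. By the Cauchy--Schwarz inequality and Proposition~\ref{prop_rem},
\[
\big|\la(\cA,\Theta)(\cA',\Theta)\ra_L\big|\le M\alpha^2\nu^{-2}R^3\|\chi\|_2\|\chi'\|_2+o(R^3),
\]
uniformly in $L$. We insert Steps 2--4 into \eqref{eq_exact}, let $L\to\infty$, and divide by $R^3$.
\end{proof}

\section{The van der Waals tail}\label{sec_proof}

\subsection{Limiting kernels}
Neither theorem requires an argument for parameters at which $A_\lambda=\infty$. So assume $A_\lambda<\infty$, and choose $R_n\to\infty$ such that
\[
R_n^3\int_{R_nS}\rT\longrightarrow A_\lambda\int_S|x|^{-6}dx .
\]
Let $K^n_{hab}(x):=R_n^3\bar G_{hab}(R_nx)$. By Lemma~\ref{lem_reduce}, for every compact $S'\subset S$,
\[
\sum_{h,a,b}\int_{S'}(K^n_{hab})^2\le8\rho_0^2R_n^3\int_{R_nS'}\bar\Gamma\le8\rho_0^2A_\lambda\int_S|x|^{-6}dx+o(1).
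\]
Along a diagonal subsequence, each $K^n_{hab}$ converges weakly in $L^2_{\mathrm{loc}}(S)$ to a function $K_{hab}$. Weak lower semicontinuity and an exhaustion of $S$ give
\begin{equation}\label{eq_final1}
A_\lambda\int_S|x|^{-6}dx\ge\frac1{8\rho_0^2}\sum_{h,a,b}\|K_{hab}\|_{L^2(S)}^2 .
\end{equation}
We have also seen that $R_n^{-3}\int_{R_nS'}\bar\Gamma\to0$. Thus Proposition~\ref{prop_dip} yields, for every test pair and all $h,a,b$,
\begin{equation}\label{eq_final2}
\nu^2\,\|K_{hab}\|_{L^2(S)}\,\|\psi\|_2\ge\alpha\rho^2\Big|\int T_{ab}\psi\Big|-M\alpha^2\nu^{-2}\|\chi\|_2\|\chi'\|_2 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm_1}}
Choose a test pair with $\int T_{11}\psi\ne0$. Since $\rho>0$, the right side of \eqref{eq_final2} is positive for $a=b=1$ once the frequency $\nu$ is large enough. For such an $h$ we have $K_{h11}\ne0$, and \eqref{eq_final1} gives $A_\lambda>0$.

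It follows that $\int_{RS}|x|^3\rT(x)\,dx$ is bounded below by a positive constant for all large $R$. Summing over $R=\lambda^n$ gives $\int|x|^3\rT(x)\,dx=\infty$. If $\rT$ were $o(|x|^{-6})$, we would have $A_\lambda=0$. \qed

\subsection{Proof of Theorem~\ref{thm_2}}
By \eqref{eq_gauss}, $e^{-j^2\beta\alpha v_0(0)/2}\le Z(f_\zeta)\le1$. So \eqref{eq_rho} and dominated convergence show that $\rho\to2\rho_0$ as $\alpha\to0$.

The constant $M$ does not depend on $\alpha$. Fix $h,a,b$ and a test pair with $\psi\neq0$, divide \eqref{eq_final2} by $\alpha$, and let $\alpha\to0$ through values with $A_\lambda<\infty$. Then take the supremum over $\psi$, using density. This gives
\[
\liminf_{\alpha\to0}\alpha^{-1}\|K_{hab}\|_{L^2(S)}\ge\frac{4\rho_0^2}{\nu^2}\,\|T_{ab}\|_{L^2(S)} .
\]
By \eqref{eq_final1}, Fatou's lemma and \eqref{eq_zeta4},
\[
\liminf_{\alpha\to0}\frac{A_\lambda}{\alpha^2}\ge\frac{16\rho_0^4}{8\rho_0^2}\cdot\frac{\beta^4}{720}\cdot6=\frac{(2\rho_0)^2\beta^4}{240}.
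\]
This proves the theorem. \qed

\appendix

\section{Moment bounds}\label{sec_app}

Here we prove the two estimates used in Lemma~\ref{lem_high}. All functions are real, all particle positions are taken at time $0$, and we write $x_s:=\omega(s\beta)$ for the particles of a loop $\omega$.

We begin with a consequence of positivity. For bounded $g\in L^2(\R^3)$ let $Y_g:=2\int\sin\phi(f_\omega)\,g^\sharp(\omega)\,d\ell_L$. By \eqref{eq_mecke},
\[
0\le\Big\la\Big(\sum_iq_ig(x_i)\Big)^2\Big\ra_L=2\int(g^\sharp)^2Z_L(f_\omega)\,d\ell_L-\E_L[Y_g^2].
\]
Hence, by \eqref{eq_free},
\begin{equation}\label{eq_Y}
\E_L[Y_g^2]\le2C_1\|g\|_2^2 .
\end{equation}

\begin{lem}\label{lem_odd}
For $0\le p\in L^1(\R^3)$ and $g\in L^2\cap L^\infty(\R^3)$,
\[
\Big\la\sum_ip(x_i)\Big(\sum_kq_k\,g(x_i-x_k)\Big)^2\Big\ra_L\le C\|p\|_1\big(\|g\|_2^2+\|g\|_\infty^2\big).
\]
\end{lem}

\begin{proof}
We split the inner sum into the particles on the same loop as $i$ and the others. At the cost of a factor $2$ we can treat the two parts separately. The first part is at most $j\|g\|_\infty$ in absolute value. By \eqref{eq_mecke} and \eqref{eq_free} it contributes at most $2C_2\|p\|_1\|g\|_\infty^2$.

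For the second part put $g_x:=g(x-\cdot)$. Expanding the square gives terms with two and with three distinct loops. By \eqref{eq_mecke} their sum is
\[
\int\sum_sp(x_s)\,\E_L\Big[2\cos\phi(f_\omega)\Big(2\int\cos\phi(f_{\omega'})\,g_{x_s}^\sharp(\omega')^2\,d\ell_L(\omega')-Y_{g_{x_s}}^2\Big)\Big]\,d\ell_L(\omega).
\]
We bound the cosines by $1$ and use \eqref{eq_free} and \eqref{eq_Y}. The result is at most $8\rho_0C_1\|p\|_1\|g\|_2^2$.
\end{proof}

\begin{lem}\label{lem_even}
Let $K\in L^2\cap L^\infty(\R^3)$, and suppose that convolution with $K$ has norm $k_0<\infty$ on $L^2(\R^3)$. Then for $u\in C_0^\infty(\R^3)$
\[
\Big\la\sum_i\Big(\sum_ku(x_k)\,K(x_i-x_k)\Big)^2\Big\ra_L\le C\|u\|_2^2\big(\|K\|_2^2+\|K\|_\infty^2+k_0^2\big).
\]
\end{lem}

\begin{proof}
We split the inner sum as before. The particles on the same loop contribute at most
\[
2\|K\|_\infty^2\int j\,(|u|^\sharp)^2\,d\ell\le2C_2\|K\|_\infty^2\|u\|_2^2 .
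\]
For the others put $g_x(y):=u(y)K(x-y)$. For each realization of $\phi$, define a function $m_\phi$ on $\R^3$ by
\[
\int g\,m_\phi=2\int\cos\phi(f_\omega)\,g^\sharp(\omega)\,d\ell_L\qquad\text{for all }g\in L^1(\R^3).
\]
By \eqref{eq_free}, $|m_\phi|\le2\rho_0$. By \eqref{eq_mecke}, the contribution of the other loops is
\[
\int\sum_s\E_L\Big[2\cos\phi(f_\omega)\Big(2\int\cos\phi(f_{\omega'})\,g_{x_s}^\sharp(\omega')^2\,d\ell_L(\omega')+\big(K*(um_\phi)\big)(x_s)^2\Big)\Big]\,d\ell_L(\omega).
\]
Bounding the explicit cosines by $1$ and using \eqref{eq_free}, we find that this is at most
\[
2\rho_0\Big(2C_1\int\|g_x\|_2^2\,dx+\E_L\big[\|K*(um_\phi)\|_2^2\big]\Big)\le2\rho_0\big(2C_1\|K\|_2^2+4\rho_0^2k_0^2\big)\|u\|_2^2 .\qedhere
\]
\end{proof}

\end{document}
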